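\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Scattering at large depth and large scale]{Scattering transforms at large depth and large scale: energy decay for arbitrary wavelets and two conjectures of Mallat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wavelet scattering transform on $\RR^d$ as its depth or its averaging scale tends to infinity. For every tight dyadic wavelet system of mild decay, we show that the energy of a Sobolev signal decreases exponentially from layer to layer. Nothing is assumed about the frequency support, so real-valued and compactly supported wavelets are covered in all dimensions.

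We use this to identify the limit of the scattering metric as a Hellinger distance, and to prove Mallat's conjecture on the convergence of the normalized scattering transform for all exponentially decaying wavelets. We also prove his conjecture that the scattering transform of a stationary Gaussian process with integrable covariance is mean-square consistent.
\end{abstract}

\maketitle

\noindent\textbf{\small Keywords:} {\small scattering transform; energy propagation; vanishing moments; compactly supported wavelets; stationary processes}

\noindent\textbf{\small AMS Subject Classification:} {\small 42C40; 42C15; 60G10; 94A12}

\section{Introduction}

Taking the modulus of a wavelet coefficient removes oscillation, and so tends to move energy from fine scales to coarse ones. Mallat's scattering transform \cite{Ma} iterates this operation. To a signal $f$ and a path $p=(\lambda_1,\dots,\lambda_n)$ of wavelet indices it assigns
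\[
U[p]f=\big|\cdots\big||f*\psi_{\lambda_1}|*\psi_{\lambda_2}\big|\cdots*\psi_{\lambda_n}\big|,\qquad S_J[p]f=U[p]f*\phi_J .
\]
Here $\phi_J$ is a low-pass filter at scale $2^J$, and $p$ runs through the set $P_J$ of paths whose steps lie in the set $\Lambda_J$ of indices of scale below $2^J$. We are interested in three statements about the long-run behaviour of this cascade.

The first is \emph{exponential energy decay}: for $f$ of positive Sobolev regularity there should be $\theta<1$ with
\begin{equation}\label{eq:goal1}
\sum_{p\in\Lambda_J^n}\|U[p]f\|^2\le C\theta^n .
\end{equation}
Mallat proved that the left-hand side tends to zero, under an implicit admissibility condition on the wavelet. Waldspurger \cite{Wa} obtained \eqref{eq:goal1} for $d=1$, for wavelets that favour positive frequencies over negative ones and vanish to order greater than one at frequency zero. Her hypothesis excludes all real-valued wavelets. The rates of Wiatowski, Grohs and B\"olcskei \cite{WGB}, and the exponential rates of F\"uhr and Getter \cite{FuGe} in arbitrary dimension, require the Fourier transform of each filter to vanish outside a cone or a similar set. This excludes all compactly supported wavelets. Some regularity of $f$ is necessary \cite{FuGe}, in contrast to the case of Gabor-type filters \cite{CL}.

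The second statement concerns the limit $J\to\infty$. Mallat normalizes $S_J[p]f$ by the response to the Dirac mass $\delta$. He shows that the normalized transform converges in norm if there are sets $\Omega_J\subset P_J$ with
\begin{equation}\label{eq:goal2}
\sum_{p\in\Omega_J}\|S_J[p]f\|^2\to\|f\|^2,\qquad
\sup_{p\in\Omega_J}\left\|\frac{S_J[p]f}{\|S_J[p]f\|}-\frac{S_J[p]\delta}{\|S_J[p]\delta\|}\right\|\to0 .
\end{equation}
He conjectures that this holds for all integrable $f$ \cite[Section 3]{Ma}.

The third statement is his conjecture \cite[Section 4]{Ma} that a stationary Gaussian process $X$ with integrable covariance has a \emph{mean-square consistent} scattering transform:
\begin{equation}\label{eq:goal3}
\lim_{J\to\infty}\sum_{p\in P_J}\EE\big|S_J[p]X-\EE\,U[p]X\big|^2=0 .
\end{equation}
We know of no earlier proof of either conjecture, for any wavelet.

In aiming beyond bandlimited wavelets we follow F\"uhr and Ghandehari \cite{FuGh}, who carry wavefront set criteria over from bandlimited wavelets to compactly supported, possibly real-valued ones. They pass through a cross-kernel and split the dilations into a set on which the desired estimate holds and a remainder. Vanishing moments then bound the remainder by a high power of a small parameter, a step they call \emph{overlap control}. Our proof of \eqref{eq:goal1} contains a similar splitting, although no theorem of \cite{FuGh} is used. One difference is that vanishing moments need not be assumed. A path which repeats one filter $N$ times supplies a cross-kernel with as many as we wish, and the error caused by the intervening moduli is paid for by the very energy loss that we want to prove.

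Borrowed ideas include the following. The inequality between the autocorrelations of $g$ and $|g|$ underlies \cite{Ma,Wa,WGB}. Nonnegative test functions whose Fourier transform is eventually negative are familiar from linear programming bounds \cite{CE}. We treat the normalized cascade as a Markov chain, as is done for quantum trajectories \cite{MK}.

\subsection{Overview of the paper and main results}
The main results are:
\begin{itemize}
\item Theorem \ref{thm:decay} and Corollary \ref{cor:decay}, which prove \eqref{eq:goal1} in every dimension for all wavelets of Definition \ref{def:system}, a class containing that of \cite{Ma};
\item Theorem \ref{thm:limit}, which for the same class computes the limit of the scattering metric and reduces \eqref{eq:goal2} to the absolute continuity of one measure with respect to another;
\item Theorem \ref{thm:exp}, which proves \eqref{eq:goal2} for all $f\in L^2$ if the wavelets decay exponentially, in particular if they are compactly supported;
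\item Theorem \ref{thm:gauss}, which proves \eqref{eq:goal3} in full, and for a much larger class of processes.
\end{itemize}
Two things are not proved here. One is \eqref{eq:goal2} for wavelets that decay only polynomially. The other is an additional assertion in Mallat's first conjecture, namely that the limit depends continuously on the path.

Section \ref{sec:basic} fixes notation. Section \ref{sec:decay} treats energy decay, on which Sections \ref{sec:limit} and \ref{sec:exp} are built. Section \ref{sec:gauss} deals with stationary processes and can be read directly after Section \ref{sec:basic}.

\section{Basic definitions regarding wavelets and scattering measures}\label{sec:basic}

Signals are real-valued, while wavelets may be complex-valued. We write $\|\cdot\|$ for the $L^2$-norm, $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}\dd x$ and $g^*(x)=\overline{g(-x)}$. Unless stated otherwise, $c,C>0$ depend only on $d$ and the wavelets.

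\subsection{Conditions on the wavelets}
Let $\psi^1,\dots,\psi^Q$ be nonzero functions on $\RR^d$, and $\Lambda=\mathbb Z\times\{1,\dots,Q\}$. For $\lambda=(j,\nu)\in\Lambda$ put
\[
\ell(\lambda)=2^j,\qquad \psi_\lambda(x)=2^{-jd}\psi^\nu(2^{-j}x),\qquad
m_\lambda(\xi)=\tfrac12\big(|\widehat{\psi_\lambda}(\xi)|^2+|\widehat{\psi_\lambda}(-\xi)|^2\big).
\]
For real $u$ one has $\|u*\psi_\lambda\|^2=\int m_\lambda|\widehat u|^2$.

\begin{defn}\label{def:system}
The $\psi^\nu$, together with a real $\phi\in L^1\cap L^2$ of integral one, form a \textbf{scattering system} if the following hold.
\begin{enumerate}
\item[(a)] For some $s\in(0,\frac12)$, we have $|\psi^\nu(x)|\le C(1+|x|)^{-d-2s}$ and $|\widehat{\psi^\nu}(\xi)|\le C(1+|\xi|)^{-2s}$.
\item[(b)] For $\xi\ne0$, we have $\sum_{\lambda}m_\lambda(\xi)=1$ and $\sum_{\ell(\lambda)\ge1}m_\lambda(\xi)=|\widehat\phi(\xi)|^2$.
\end{enumerate}
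\end{defn}

Condition (b) is the Littlewood--Paley condition of \cite{Ma} for real signals. There the $\psi^\nu$ are rotations of one function which, like its first two derivatives, is $O(|x|^{-d-2})$, so (a) holds as well. The Haar, Daubechies and Battle--Lemari\'e wavelets and their tensor products are further examples.

We fix a scattering system and the number $s$ for the whole paper. By (b), $\widehat{\psi^\nu}(0)=0$, and then (a) gives $|\widehat{\psi^\nu}(\xi)|\le C|\xi|^{2s}$. Hence
\begin{equation}\label{eq:m}
m_\lambda(\xi)\le C\min(t,t^{-1})^{4s},\qquad t=\ell(\lambda)|\xi| .
\end{equation}

\subsection{The scattering transform and its path measures}
Let $U[\lambda]f=|f*\psi_\lambda|$. For finite paths, written by concatenation, let $U[\emptyset]f=f$ and $U[p\lambda]f=U[\lambda]U[p]f$. Put $\phi_J=2^{-Jd}\phi(2^{-J}\cdot)$, $\Lambda_J=\{\lambda:\ell(\lambda)<2^J\}$ and $P_J=\bigcup_{n\ge0}\Lambda_J^n$. We regard $S_Jf=(S_J[p]f)_{p\in P_J}$ as an element of $\ell^2(P_J;L^2)$. Condition (b), the inequality $||a|-|b||\le|a-b|$ and induction give
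\begin{gather}
\sum_{p\in\Lambda^n}\|U[p]f-U[p]g\|^2\le\|f-g\|^2,\qquad \|S_Jf-S_Jg\|\le\|f-g\|,\label{eq:nonexp}\\
\|f\|^2=\sum_{i<n}\sum_{p\in\Lambda_J^i}\|S_J[p]f\|^2+\sum_{p\in\Lambda_J^n}\|U[p]f\|^2 .\label{eq:balance}
\end{gather}

Let $C(p)\subset\Lambda^{\mathbb N}$ be the set of infinite paths beginning with $p$. Since $\sum_\lambda\|U[p\lambda]f\|^2=\|U[p]f\|^2$, there is a unique Borel measure $\mu_f$ on $\Lambda^{\mathbb N}$ with
\[
\mu_f(C(p))=\|U[p]f\|^2 .
\]
With $U[\lambda]\delta=|\psi_\lambda|$, the same formula defines the $\sigma$-finite \emph{Dirac scattering measure} $\mu_\delta$ of \cite{Ma}. For all Borel sets $A$ and $f,g\in L^2$,
\begin{equation}\label{eq:lip}
\big|\mu_f(A)^{1/2}-\mu_g(A)^{1/2}\big|\le\|f-g\| .
\end{equation}
This follows from \eqref{eq:nonexp} if $A$ depends on finitely many coordinates, and then in general from the monotone class theorem.

For $p\in P_J$ let $C_J(p)=\bigcup_{\ell(\lambda)\ge2^J}C(p\lambda)$. These sets are disjoint, and $\mu_f(C_J(p))=\|S_J[p]f\|^2$, also for $f=\delta$. Mallat's \emph{normalized scattering transform} at scale $2^J$ is
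\[
\overline S_Jf=\sum_{p\in P_J}\frac{\|S_J[p]f\|}{\|S_J[p]\delta\|}\,\mathbf 1_{C_J(p)},
\]
where terms with zero denominator are omitted.

\subsection{Random paths}\label{sub:random}
We also apply $U[p]$ componentwise to pairs $w=(u,v)$, viewed as $\RR^2$-valued functions, and put $\mu_w=\mu_u+\mu_v$. Let $w\neq0$ be a signal or a pair. Under the probability measure $\PP=\mu_w/\|w\|^2$, we denote the coordinates of the path by $\lambda_n$ and their filtration by $(\cF_n)$. We put $\ell_n=\ell(\lambda_n)$ and $w_n=U[\lambda_1\cdots\lambda_n]w$. Then
\[
\PP(\lambda_{n+1}=\lambda\mid\cF_n)=\|w_n*\psi_\lambda\|^2/\|w_n\|^2 .
\]
We will use L\'evy's extension of the Borel--Cantelli lemma \cite[Theorem 12.15]{Wi}. It says that, up to a null set, events $A_n\in\cF_n$ occur infinitely often exactly when $\sum_n\PP(A_{n+1}\mid\cF_n)=\infty$.

\section{Energy decay: wavelets of arbitrary frequency support}\label{sec:decay}

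We measure how much energy remains at fine scales by the Sobolev seminorm
\[
\cE(g)=\int|\xi|^{2s}|\widehat g(\xi)|^2\dd\xi=c_s\int\frac{\|g-g(\cdot-h)\|^2}{|h|^{d+2s}}\dd h ,
\]
and we write $\cG(g)=\cE(g)-\cE(|g|)$ for the loss caused by the modulus. The first lemma says that this loss controls how much the modulus can change the power spectrum.

\begin{lem}\label{lem:modulus}
Let $g\in H^s$ be complex-valued. Then $\cG(g)\ge0$. If $k\in L^1$ is real and even, and $|k(h)|\le B|h|^{-d-2s}$, then
\[
\left|\int\widehat k\,\big|\widehat{|g|}\big|^2-\int\widehat k\,|\widehat g|^2\right|\le \frac{B}{2c_s}\,\cG(g).
\]
If moreover $k\ge0$, the first integral is nonnegative.
\end{lem}

\begin{proof}
Let $A_g(h)=\operatorname{Re}\int g(x)\overline{g(x-h)}\dd x$. Then $A_{|g|}\ge0$ and $A_{|g|}\ge A_g$. All claims now follow from the identities
\[
\cG(g)=2c_s\int\frac{A_{|g|}(h)-A_g(h)}{|h|^{d+2s}}\dd h,\qquad \int\widehat k\,|\widehat g|^2=\int kA_g .\qedhere
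\]
\end{proof}

\subsection{Vanishing moments and overlap control}
The Fourier transform of $e^{-2\pi t|x|}$ is a positive multiple of $t(t^2+|\xi|^2)^{-(d+1)/2}$. Differentiating at $t=1$, we see that a positive multiple $k$ of $|x|e^{-2\pi|x|}$ satisfies
\[
\widehat k(\xi)=(d-|\xi|^2)(1+|\xi|^2)^{-(d+3)/2}.
\]
Thus $k\ge0$, whereas $\widehat k$ is negative outside a ball. For $\rho>0$ and $i\ge0$ we define the cross-kernels $k_{\lambda,i}$ by
\[
\widehat{k_{\lambda,i}}(\xi)=\ell(\lambda)^{-2s}\,\widehat k\big(\ell(\lambda)\xi/\rho\big)\,m_\lambda(\xi)^i .
\]

\begin{lem}\label{lem:overlap}
There are $N\in\mathbb N$ and $\rho,B,c>0$ with the following properties.
\begin{enumerate}
\item[(a)] For $0\le i\le N$, the kernel $k_{\lambda,i}$ is integrable, real and even, and $|k_{\lambda,i}(h)|\le B|h|^{-d-2s}$. Moreover $k_{\lambda,0}\ge0$.
\item[(b)] For $\xi\ne0$, we have $\sum_\lambda|\widehat{k_{\lambda,N}}(\xi)|\le C|\xi|^{2s}$ and $\sum_\lambda\widehat{k_{\lambda,N}}(\xi)\le-c|\xi|^{2s}$.
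\end{enumerate}
\end{lem}

\begin{proof}
The function $m_\lambda$ is the Fourier transform of the even function $\operatorname{Re}(\psi_\lambda*\psi_\lambda^*)$. The class of functions bounded by a multiple of $(1+|x|)^{-d-2s}$ is closed under convolution. By scaling, it follows that $|k_{\lambda,i}(h)|\le B\,(\ell(\lambda)+|h|)^{-d-2s}$, with $B$ depending on $N$ and $\rho$ but not on $\lambda$. This proves (a).

Both sums in (b) are multiplied by $2^{2s}$ when $\xi$ is doubled, so we may assume $1\le|\xi|<2$. The first estimate then follows from \eqref{eq:m}. For the second, fix $N$ with $4sN-2s>d+1$, and split the scales into two sets.

If $\ell(\lambda)|\xi|\ge\sqrt d\rho$, the term is nonpositive. By \eqref{eq:m} and $\sum m_\lambda=1$, there are $c_0,j_0>0$, independent of $\xi$, such that $m_\lambda(\xi)\ge c_0$ for some $\lambda=(j,\nu)$ with $|j|\le j_0$. For small $\rho$, this term alone is at most $-c\,c_0^N\rho^{d+1}$.

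On the remaining scales we use the vanishing of $m_\lambda^N$ at the origin. As $\widehat k\le d$, they contribute at most
\[
C_N\sum_{2^j\le\sqrt d\rho}2^{j(4sN-2s)}\le C_N'\,\rho^{4sN-2s}.
\]
By the choice of $N$, the negative term dominates once $\rho$ is small enough.
\end{proof}

\begin{thm}\label{thm:decay}
There are $C>0$ and $\theta\in(0,1)$ such that, for all real $f\in H^s$ and $n\ge0$,
\[
\sum_{p\in\Lambda^n}\cE(U[p]f)\le C\theta^n\cE(f).
\]
\end{thm}

\begin{proof}
Denote the left-hand side by $\cE_n$. For real $u$ we have $\sum_\lambda\cE(u*\psi_\lambda)=\cE(u)$, and therefore
\begin{equation}\label{eq:loss}
\cE_{i-1}-\cE_i=\sum_{p\in\Lambda^{i-1}}\sum_{\lambda}\cG(U[p]f*\psi_\lambda)\ge0 .
\end{equation}
We only keep track of the paths which repeat a single index. Let $u_{\lambda,0}=f$ and, for $1\le i\le N$,
\[
g_{\lambda,i}=u_{\lambda,i-1}*\psi_\lambda,\qquad u_{\lambda,i}=|g_{\lambda,i}| .
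\]
For $0\le i\le N$ put $I_{\lambda,i}=\int\widehat{k_{\lambda,N-i}}\,|\widehat{u_{\lambda,i}}|^2$. Since $u_{\lambda,i-1}$ is real, its power spectrum is even, and hence
\[
I_{\lambda,i-1}=\int\widehat{k_{\lambda,N-i}}\,m_\lambda\,|\widehat{u_{\lambda,i-1}}|^2=\int\widehat{k_{\lambda,N-i}}\,|\widehat{g_{\lambda,i}}|^2 .
\]
Lemmas \ref{lem:modulus} and \ref{lem:overlap}(a) give $I_{\lambda,i}-I_{\lambda,i-1}\le C\cG(g_{\lambda,i})$ and $I_{\lambda,N}\ge0$. Consequently $-I_{\lambda,0}\le C\sum_{i=1}^N\cG(g_{\lambda,i})$. We sum over $\lambda$ and use Lemma \ref{lem:overlap}(b) and \eqref{eq:loss}:
\[
c\,\cE_0\le-\sum_\lambda I_{\lambda,0}\le C\sum_{i=1}^N\sum_\lambda\cG(g_{\lambda,i})\le C(\cE_0-\cE_N).
\]
Thus $\cE_N\le\theta_0\cE_0$, with $\theta_0<1$ independent of $f$. Applying this to each $U[p]f$ gives $\cE_{n+N}\le\theta_0\cE_n$. Since $\cE_n$ is nonincreasing, the theorem follows.
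\end{proof}

\begin{cor}\label{cor:decay}
For all real $f\in L^2$, $J\in\mathbb Z$ and $n\ge0$,
\[
\sum_{p\in\Lambda_J^{n+1}}\|U[p]f\|^2\le C\int\min\big(1,\theta^n|2^J\xi|^{2s}\big)|\widehat f(\xi)|^2\dd\xi .
\]
In particular $\|S_Jf\|=\|f\|$, and the decay is exponential if $f\in H^t$ for some $t>0$.
\end{cor}

\begin{proof}
By \eqref{eq:m}, $\sum_{\lambda\in\Lambda_J}m_\lambda(\xi)\le C|2^J\xi|^{2s}$. For $f\in H^s$, the theorem therefore bounds the left-hand side by $C2^{2Js}\theta^n\cE(f)$. For general $f$, apply this to the part of $f$ with frequencies $\theta^n|2^J\xi|^{2s}\le1$, and apply \eqref{eq:nonexp} to the rest. The last assertions follow from \eqref{eq:balance} and from $\min(1,a)\le a^{\min(1,t/s)}$.
\end{proof}

\begin{remark}\label{rem:filtration}
By the corollary, the paths with unbounded scales form a set of full measure for every $\mu_f$ and for $\mu_\delta$. On this set the partitions $\{C_J(p):p\in P_J\}$ become finer as $J$ grows. They generate the Borel $\sigma$-algebra, because $C(p')$ is a union of their members as soon as $p'\in P_J$. Martingale convergence therefore applies to these partitions.
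\end{remark}

\section{The large-scale limit: wavelets of polynomial decay}\label{sec:limit}

A wavelet of very large scale cannot tell a nonnegative function from a multiple of $\delta$. So after a sufficiently large jump in scale, two cascades become nearly proportional, and \eqref{eq:nonexp} keeps them so. The issue is to show that such a jump occurs along almost every path, and this is where Theorem \ref{thm:decay} enters.

Let $\omega(t)=\max_\nu\sup_{|y|\le t}\|\psi^\nu(\cdot-y)-\psi^\nu\|$. This function is bounded, and $\omega(t)\to0$ as $t\to0$. If $w\in L^1\cap L^2$ is a nonnegative signal or a pair of such signals, Minkowski's inequality gives
\begin{equation}\label{eq:jump}
\Big\|U[\lambda]w-|\psi_\lambda|\int w\Big\|\le\ell(\lambda)^{-d/2}\int|w(y)|\,\omega\big(|y|/\ell(\lambda)\big)\dd y .
\end{equation}
This should be compared with $\|\psi_\lambda\|$, which lies between two constant multiples of $\ell(\lambda)^{-d/2}$.

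\subsection{The spatial extent of the cascade}
Put $\sigma=d/2+s$. For a pair $w\ne0$ with $(1+|x|)^\sigma w\in L^2$, we define its radius and its filling ratio by
\[
r(w)=\left(\frac{\||x|^\sigma w\|}{\|w\|}\right)^{1/\sigma},\qquad \gamma(w)=\frac{\|w\|_1^2}{r(w)^d\|w\|^2}.
\]
The radius can only grow appreciably when the filling ratio is not small.

\begin{lem}\label{lem:radius}
With $r=r(w)$ and $\gamma=\gamma(w)$, we have $\cE(w)\ge c\,r^{-2s}\|w\|^2$ and
\[
\sum_{\lambda:\,U[\lambda]w\neq0}\frac{\|U[\lambda]w\|^2}{\|w\|^2}\,r(U[\lambda]w)^\sigma\le(1+C\gamma^{s/d})\,r^\sigma .
\]
\end{lem}

\begin{proof}
Assume $\|w\|=1$. Then $\|(1+|x|/r)^\sigma w\|\le C$. Since $\sigma>d/2$, both $\|w\|_1$ and $\||x|^{d/2}w\|$ are at most $Cr^{d/2}$. In particular $|\widehat w|\le Cr^{d/2}$, so a ball $|\xi|\le c/r$ carries at most half of the energy. This gives the first claim.

Distinguishing $|z|\le|y|/2$ from $|z|>|y|/2$, one finds
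\[
\big||y+z|^\sigma-|y|^\sigma\big|\le C\big(|z|^s|y|^{d/2}+|z|^\sigma\big).
\]
Both $\||z|^s\psi_\lambda\|_1$ and $\||z|^\sigma\psi_\lambda\|$ are at most $C\ell(\lambda)^s$. Hence Young's inequality yields
\[
\||x|^\sigma(w*\psi_\lambda)\|\le\|(|x|^\sigma w)*\psi_\lambda\|+Cr^{d/2}\ell(\lambda)^s .
\]
The sum to be estimated equals $\sum_\lambda\|w*\psi_\lambda\|\,\||x|^\sigma(w*\psi_\lambda)\|$. By the Cauchy--Schwarz inequality and Definition \ref{def:system}(b), it is at most
\[
r^\sigma+Cr^{d/2}\sum_\lambda\ell(\lambda)^s\|w*\psi_\lambda\| .
\]
Finally,
\[
\|w*\psi_\lambda\|\le\min\big(1,\|w\|_1\|\psi_\lambda\|\big)\le C\min\big(1,(\gamma^{1/d}r/\ell(\lambda))^{d/2}\big).
\]
As $0<s<d/2$, the last sum is at most $C(\gamma^{1/d}r)^s$.
\end{proof}

We call a pair $w$ \emph{$\eta$-aligned} if $\|w-(ah,bh)\|\le\eta\|w\|$ for some real $h\in L^2$ and some $a,b\ge0$.

\begin{prop}\label{prop:align}
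Let $w\neq0$ be a pair of real functions in $C_c^\infty$, and $\eta>0$. Then $\mu_w$-almost every path has an initial segment $p$ such that $U[p]w$ is $\eta$-aligned.
\end{prop}

\begin{proof}
We use the notation of Subsection \ref{sub:random}, with $r_n=r(w_n)$ and $\gamma_n=\gamma(w_n)$. Lemma \ref{lem:radius} and Theorem \ref{thm:decay} give
\[
\EE\,r_n^{-2s}\le C\|w\|^{-2}\sum_{p\in\Lambda^n}\cE(U[p]w)\le C_w\theta^n .
\]
Thus $\sum_n\theta^{-n/2}r_n^{-2s}<\infty$ almost surely, so $r_n$ grows at least exponentially. On the other hand, the lemma shows that
\[
r_n^\sigma\prod_{i<n}(1+C\gamma_i^{s/d})^{-1}
\]
is a nonnegative supermartingale, and hence almost surely bounded. On the event $\gamma_n\to0$, this forces subexponential growth of $r_n$. Therefore $\limsup\gamma_n>0$ almost surely.

Fix $\gamma_*>0$, and suppose that $n\ge1$, $\gamma_n\ge\gamma_*$ and $\ell(\lambda)\ge Kr_n$. By the Cauchy--Schwarz inequality, the integral on the right of \eqref{eq:jump}, for $w_n$, is at most
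\[
\varepsilon_K\,r_n^{d/2}\|w_n\|,\qquad\text{where}\quad \varepsilon_K^2=C\int\frac{\omega(|y|/K)^2}{(1+|y|)^{2\sigma}}\dd y\to0\quad(K\to\infty).
\]
The components of $w_n$ are nonnegative, so
\[
\Big|\int w_n\Big|\ge\tfrac12\|w_n\|_1\ge\tfrac12\gamma_*^{1/2}r_n^{d/2}\|w_n\| .
\]
Hence, for some $K=K(\eta,\gamma_*)$, the pair $U[\lambda]w_n$ is $\eta$-aligned and has norm at least $\frac12|\int w_n|\,\|\psi_\lambda\|$. Choosing $\lambda$ with $Kr_n\le\ell(\lambda)<2Kr_n$, we obtain
\[
\PP(w_{n+1}\text{ is $\eta$-aligned}\mid\cF_n)\ge c\,\gamma_*K^{-d}\qquad\text{on }\{\gamma_n\ge\gamma_*\}.
\]
By L\'evy's lemma, alignment occurs almost surely on $\{\limsup\gamma_n>\gamma_*\}$. Now let $\gamma_*\to0$.
\end{proof}

\subsection{The limit metric}

\begin{thm}\label{thm:limit}
Let $f,g\in L^2$ be real.
\begin{enumerate}
\item[(a)] With $\mu=\mu_f+\mu_g$, we have
\[
\lim_{J\to\infty}\|S_Jf-S_Jg\|^2=\int\Big(\sqrt{\mathrm d\mu_f/\mathrm d\mu}-\sqrt{\mathrm d\mu_g/\mathrm d\mu}\Big)^2\dd\mu .
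\]
\item[(b)] If $\mu_f\ll\mu_\delta$, then \eqref{eq:goal2} holds, and $\overline S_Jf\to\sqrt{\mathrm d\mu_f/\mathrm d\mu_\delta}$ in $L^2(\mu_\delta)$.
\end{enumerate}
\end{thm}

\begin{proof}
For $x,y\in L^2$ let $\vartheta(x,y)=\big\|x/\|x\|-y/\|y\|\big\|$, with $\vartheta=2$ if $x$ or $y$ vanishes. Then $\|x-y\|^2-(\|x\|-\|y\|)^2=\|x\|\|y\|\vartheta(x,y)^2$. For $w=(f,g)$, write $x_p=S_J[p]f$ and $y_p=S_J[p]g$, and put
\[
\Gamma_J(w)=\|S_Jf-S_Jg\|^2-\sum_{p\in P_J}(\|x_p\|-\|y_p\|)^2=\sum_{p\in P_J}\|x_p\|\|y_p\|\vartheta(x_p,y_p)^2 .
\]
By Remark \ref{rem:filtration}, $\sum_p(\|x_p\|-\|y_p\|)^2$ converges to the integral in (a). So we must show that $\Gamma_J(w)\to0$.

From \eqref{eq:nonexp} we get
\[
|\Gamma_J(w)-\Gamma_J(w')|\le C\|w-w'\|(\|w\|+\|w'\|),
\]
uniformly in $J$. We may therefore assume $f,g\in C_c^\infty$ and $w\neq0$. Since $\Gamma_J(ah,bh)=0$ for $a,b\ge0$, the same estimate shows that $\Gamma_J(w')\le C\eta\|w'\|^2$ for every $\eta$-aligned pair $w'$, where $\eta\le1$.

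By Proposition \ref{prop:align}, there is a finite set $T$ of paths, none extending another, such that $U[p]w$ is $\eta$-aligned for all $p\in T$ and
\[
\sum_{p\in T}\|U[p]w\|^2\ge(1-\eta)\|w\|^2 .
\]
Let $J$ be so large that $T\subset P_J$. The paths beginning with a given $p\in T$ contribute $\Gamma_J(U[p]w)$ to $\Gamma_J(w)$. By Corollary \ref{cor:decay}, the sum of $\|x_p\|^2+\|y_p\|^2$ over the paths that begin with no element of $T$ is at most $\eta\|w\|^2$. Hence $\Gamma_J(w)\le C\eta\|w\|^2$, which proves (a).

For (b), fix $\lambda$ and apply the above to $u=U[\lambda]f$ and $v=|\psi_\lambda|$, so that now $x_p=S_J[p]u$ and $y_p=S_J[p]v$. The hypothesis implies $\mu_u\ll\mu_v$. Let $A_{J,\eta}$ be the union of the sets $C_J(p)$ with $\|y_p\|<\eta\|x_p\|$. Then $\mu_v(A_{J,\eta})\le\eta^2\|u\|^2$, so $\mu_u(A_{J,\eta})\to0$ as $\eta\to0$, uniformly in $J$. Since
\[
\sum_{p\in P_J}\|x_p\|^2\vartheta(x_p,y_p)^2\le4\mu_u(A_{J,\eta})+\eta^{-1}\Gamma_J(u,v),
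\]
the left-hand side tends to zero as $J\to\infty$. We sum over $\lambda$ by dominated convergence. For the empty path we note that $\|f*\phi_J\|\to0$. This gives
\[
\sum_{p\in P_J}\|S_J[p]f\|^2\,\vartheta\big(S_J[p]f,S_J[p]\delta\big)^2\to0 .
\]
Let $\Omega_J$ consist of the paths for which this $\vartheta$ is at most $\eta_J$, where $\eta_J\to0$ sufficiently slowly. Then \eqref{eq:goal2} follows from Chebyshev's inequality and $\|S_Jf\|=\|f\|$.

Finally, $(\overline S_Jf)^2$ is the conditional expectation of $\mathrm d\mu_f/\mathrm d\mu_\delta$ given the partition $\{C_J(p)\}$. By Remark \ref{rem:filtration}, it converges to this density in $L^1(\mu_\delta)$. The square roots therefore converge in $L^2(\mu_\delta)$.
\end{proof}

\section{The large-scale limit: exponentially decaying wavelets}\label{sec:exp}

To prove absolute continuity, we must follow the cascade of one function along the paths that are typical for another. This calls for a bound on the spatial extent that is valid along \emph{every} path. In this section we assume that
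\begin{equation}\label{eq:expdecay}
\int e^{a|x|}|\psi^\nu(x)|\dd x<\infty\qquad\text{for some $a>0$ and all $\nu$.}
\end{equation}
For nonzero $u\ge0$ and $L>0$, put
\[
R_L(u)=\frac La\log\frac{\int e^{a|x|/L}u(x)\dd x}{\int u}.
\]
By Jensen's inequality, $R_L(u)$ is nonincreasing in $L$, and $\int|x|u\le R_L(u)\int u$. In particular
\begin{equation}\label{eq:lowfreq}
|\widehat u(\xi)|\ge\tfrac12\|u\|_1\qquad\text{for }|\xi|\le(4\pi R_L(u))^{-1}.
\end{equation}

\begin{lem}\label{lem:extent}
If $R_L(u)<\infty$ and $\ell=\ell(\lambda)\le L$, then $U[\lambda]u\ne0$, and for every $\eta>0$,
\[
R_L(U[\lambda]u)\le(1+\eta)R_L(u)+C_\eta L^2/\ell .
\]
\end{lem}

\begin{proof}
Write $R=R_L(u)$. By \eqref{eq:expdecay},
\[
\int e^{a|x|/L}|u*\psi_\lambda|\le C\int e^{a|x|/L}u .
\]
The functions $\widehat{\psi^\nu}$ are real-analytic and nonzero. Hence there is $M$ with $\sup_{|\xi|\le t}|\widehat{\psi^\nu}(\xi)|\ge c\min(1,t)^M$ for all $t>0$. Together with \eqref{eq:lowfreq}, this gives
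\[
\|u*\psi_\lambda\|_1\ge\|\widehat u\,\widehat{\psi_\lambda}\|_\infty\ge c\min(1,\ell/R)^M\|u\|_1 .
\]
Therefore $R_L(U[\lambda]u)\le R+C_0L\big(1+\log_+(R/\ell)\big)$. It remains to insert
\[
\log_+\frac R\ell\le\log_+\frac{\eta R}{C_0L}+\log_+\frac{C_0L}{\eta\ell}\le\frac{\eta R}{C_0L}+\frac{C_0L}{\eta\ell}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:ac}
Let $u\in H^s$ and $v\in L^2$ be nonnegative and nonzero, with $R_{\ell_0}(u)$ and $R_{\ell_0}(v)$ finite for some $\ell_0>0$. Then $\mu_u\ll\mu_v$.
\end{prop}

\begin{proof}
We work under $\PP=\mu_u/\|u\|^2$ and define $u_n$ and $v_n$ along the same random path. Constants may depend on $u$, $v$ and $\ell_0$.

\emph{Step 1: the scales increase.} By \eqref{eq:m}, all real $h$ satisfy
\[
\sum_\lambda\ell(\lambda)^{-2s}\|U[\lambda]h\|^2\le C\cE(h),\qquad \sum_\lambda\ell(\lambda)^{2s}\cE(U[\lambda]h)\le C\|h\|^2 .
\]
Let $1\le i<n$. We apply the first inequality at step $n$, Theorem \ref{thm:decay} to the steps in between, and the second inequality at step $i$. This gives
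\[
\sum_{p\in\Lambda^n}\Big(\frac{\ell_i}{\ell_n}\Big)^{2s}\|U[p]u\|^2\le C\theta^{n-i}\sum_{p\in\Lambda^i}\ell_i^{2s}\cE(U[p]u)\le C\theta^{n-i}\|u\|^2 .
\]
For $i=0$ we stop after the first estimate and use $u\in H^s$. Thus $\EE(\ell_i/\ell_n)^{2s}\le C\theta^{n-i}$ for $0\le i\le n$. With $L_i=\max(\ell_0,\dots,\ell_i)$, a geometric series now gives
\begin{equation}\label{eq:scales}
\EE(L_i/\ell_n)^{2s}\le C\theta^{n-i}\qquad(0\le i\le n).
\end{equation}

\emph{Step 2: the scales keep up with the extent.} Let $R_n$ be the larger of $R_{L_n}(u_n)$ and $R_{L_n}(v_n)$, and choose $\eta$ with $(1+\eta)^s\theta^{1/2}<1$. Lemma \ref{lem:extent} and the monotonicity in $L$ imply
\[
R_n\le C\sum_{i=0}^n(1+\eta)^{n-i}L_i^2/\ell_i .
\]
Since $s<1$, the Cauchy--Schwarz inequality and \eqref{eq:scales} yield
\[
\EE\Big(\frac{R_n}{\ell_{n+1}}\Big)^s\le C\sum_{i=0}^n(1+\eta)^{s(n-i)}\Big(\EE\Big(\frac{L_i}{\ell_i}\Big)^{2s}\,\EE\Big(\frac{L_i}{\ell_{n+1}}\Big)^{2s}\Big)^{1/2}\le C .
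\]
By Fatou's lemma, $\liminf R_n/\ell_{n+1}<\infty$ almost surely.

\emph{Step 3: arbitrarily large jumps occur.} If $t\le2^J<2t$, then
\[
\PP(\ell_{n+1}\ge t\mid\cF_n)=\|u_n*\phi_J\|^2/\|u_n\|^2 .
\]
This is at most $Ct^{-d}\|u_n\|_1^2/\|u_n\|^2$. If $t\ge R_n$, it is also at least $ct^{-d}\|u_n\|_1^2/\|u_n\|^2$, by \eqref{eq:lowfreq} and $\widehat\phi(0)=1$. So for $K,K'\ge1$,
\[
\PP(\ell_{n+1}\ge KR_n\mid\cF_n)\ge c(KK')^{-d}\,\PP(\ell_{n+1}\ge R_n/K'\mid\cF_n).
\]
By Step 2 and L\'evy's lemma, the right-hand side almost surely has a divergent sum for some integer $K'$. A second application of L\'evy's lemma shows that, for every $K$, we have $\ell_{n+1}\ge KR_n$ infinitely often almost surely.

\emph{Step 4: conclusion.} Suppose that $\ell_{n+1}\ge KR_n$. By Markov's inequality, at most the fraction $K^{-1/2}$ of $\int u_n$ lies outside the ball of radius $K^{-1/2}\ell_{n+1}$. The same holds for $v_n$. By \eqref{eq:jump}, both $u_{n+1}/\int u_n$ and $v_{n+1}/\int v_n$ are therefore within distance
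\[
C\big(\omega(K^{-1/2})+K^{-1/2}\big)\|\psi_{\lambda_{n+1}}\|
\]
of $|\psi_{\lambda_{n+1}}|$. So, given $\varepsilon>0$, almost every path has a shortest initial segment $p$ such that
\[
\|U[p]u-b_pU[p]v\|\le\varepsilon\|U[p]u\|\qquad\text{for some }b_p>0 .
\]
The corresponding cylinders $C(p)$ are disjoint. If $\mu_v(A)=0$, then \eqref{eq:lip}, applied to $U[p]u$ and $b_pU[p]v$, gives $\mu_u(A\cap C(p))\le\varepsilon^2\mu_u(C(p))$. Hence $\mu_u(A)\le\varepsilon^2\|u\|^2$, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{thm}\label{thm:exp}
Assume \eqref{eq:expdecay}. Then every real $f\in L^2(\RR^d)$ satisfies \eqref{eq:goal2}, and $\overline S_Jf$ converges in $L^2(\mu_\delta)$ to $\overline Sf=\sqrt{\mathrm d\mu_f/\mathrm d\mu_\delta}$. For all real $f,g\in L^2$,
\[
\|\overline Sf\|_{L^2(\mu_\delta)}=\|f\|,\qquad \|\overline Sf-\overline Sg\|_{L^2(\mu_\delta)}=\lim_{J\to\infty}\|S_Jf-S_Jg\| .
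\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:limit}, it suffices to show $\mu_f\ll\mu_\delta$. By \eqref{eq:lip}, we may assume $f\in C_c^\infty$. For each $\lambda$ with $U[\lambda]f\ne0$, Proposition \ref{prop:ac} applies to $u=U[\lambda]f$, $v=|\psi_\lambda|$ and $\ell_0=\ell(\lambda)$. It shows that $\mu_f\ll\mu_\delta$ on $C(\lambda)$.
\end{proof}

\section{Stationary processes}\label{sec:gauss}

Let $Z$ be a real stationary Gaussian process on $\RR^d$, continuous in mean square, whose covariance has a spectral measure $\varrho$ without atoms. This is the case if the covariance is integrable. Translations act by a unitary group $(T_x)$ on the square-integrable functionals of $Z$. By a \emph{process over $Z$} we mean $X(x)=T_xX_0$, where $X_0$ is any real functional of this kind. If $X$ is a process over $Z$, so is each $U[p]X$. All expectations are taken at $x=0$.

Let $\Pi_i$ be the projection onto the $i$th Wiener chaos, which commutes with the $T_x$. On that chaos, the spectral type of $(T_x)$ is the $i$-fold convolution power of $\varrho$. It has no atom for $i\ge1$, so the only invariant functionals are the constants. The spectral theorem and Definition \ref{def:system}(b) therefore give, for every process $Y$ over $Z$,
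\begin{equation}\label{eq:parseval}
\sum_\lambda\EE|Y*\psi_\lambda|^2=\Var Y,\qquad \EE|Y*\phi_J|^2+\sum_{\lambda\in\Lambda_J}\EE|Y*\psi_\lambda|^2=\EE Y^2 .
\end{equation}

For a real or complex functional $G$, let $\cI(G)=\sum_ii\,\EE|\Pi_iG|^2$ be the Gaussian Dirichlet form. We use two standard facts. The first is $\cI(|G|)\le\cI(G)$, which follows from the Lipschitz chain rule \cite[Proposition 1.2.4]{Nu}. The second is the logarithmic Sobolev inequality of Gross \cite{Gr}: for real $F$,
\[
\EE(F^2\log F^2)-\EE F^2\log\EE F^2\le2\,\cI(F).
\]

\begin{thm}\label{thm:gauss}
Every process $X$ over $Z$, and in particular $Z$ itself, satisfies \eqref{eq:goal3} and
\[
\sum_{n\ge0}\sum_{p\in\Lambda^n}\big(\EE\,U[p]X\big)^2=\EE X^2 .
\]
Moreover, $\sum_{p\in\Lambda^n}\EE(U[p]Z)^2\le3\Var Z/\log n$ for $n\ge2$.
\end{thm}

\begin{proof}
Put
\[
\cN_n=\sum_{p\in\Lambda^n}\EE(U[p]X)^2,\qquad a_n=\sum_{p\in\Lambda^n}(\EE\,U[p]X)^2 .
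\]
By \eqref{eq:parseval}, $\cN_{n+1}=\cN_n-a_n$. We have to show that $\cN_n\to0$.

Assume first that $I=\cI(X_0)$ is finite. Applying \eqref{eq:parseval} to each $\Pi_iY$ gives $\sum_\lambda\cI(Y*\psi_\lambda)=\cI(Y)$. Hence, by induction,
\begin{equation}\label{eq:dirichlet}
\sum_{p\in\Lambda^n}\cI(U[p]X)\le I\qquad\text{for all }n .
\end{equation}
Let $F\ge0$ be nonzero. Jensen's inequality, for the probability measure with density $F^2/\EE F^2$, gives
\[
\EE(F^2\log F^2)\ge-2\,\EE F^2\,\log\frac{\EE F}{\EE F^2}.
\]
Combined with Gross's inequality, this yields
\[
(\EE F)^2\ge\EE F^2\,\exp\big(-2\,\cI(F)/\EE F^2\big).
\]
We sum this over $F=U[p]X(0)$ with $p\in\Lambda^n$ and $n\ge1$. The convexity of the exponential and \eqref{eq:dirichlet} give
\[
a_n\ge\cN_n\,e^{-2I/\cN_n}\qquad\text{whenever }\cN_n>0 .
\]
The right-hand side is increasing in $\cN_n$, and the sequence $\cN_n$ is nonincreasing. Therefore
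\[
n\,\cN_ne^{-2I/\cN_n}\le a_1+\dots+a_n\le\cN_1=\Var X\le I .
\]
With $t=I/\cN_n$, this implies $n\le te^{2t}\le e^{3t}$, that is, $\cN_n\le3I/\log n$. For $X=Z$ we have $I=\Var Z$.

A general $X_0$ is an $L^2$-limit of finite chaos expansions. As in \eqref{eq:nonexp}, $\cN_n^{1/2}$ is a $1$-Lipschitz function of $X_0$. So $\cN_n\to0$ in all cases, and $\sum_na_n=\EE X^2$.

Finally, $\EE S_J[p]X=\EE\,U[p]X$, and \eqref{eq:parseval} implies $\sum_{p\in P_J}\EE(S_J[p]X)^2\le\EE X^2$. Thus the sum in \eqref{eq:goal3} is at most
\[
\EE X^2-\sum_{p\in P_J}(\EE\,U[p]X)^2 .
\]
This tends to zero, because $P_J$ increases to the set of all finite paths.
\end{proof}

\subsection{Discussion, comparison and open questions}

Corollary \ref{cor:decay} has the same form as the estimate of \cite{Wa}, but it holds in every dimension and needs no asymmetry between $\xi$ and $-\xi$. Only even test functions occur in the proof. So the inability of real wavelets to distinguish opposite directions, which \cite{FuGh} has to work around, does no harm here. The corollary also shows that Mallat's admissibility condition is not needed for the conservation of energy. The price of this generality is that our value of $\theta$ is far from optimal. For specific bandlimited wavelets, the explicit rates of \cite{WGB,FuGe} are more informative.

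For wavelets of polynomial decay, such as the analytic spline wavelet used in the numerical examples of \cite{Ma}, Theorem \ref{thm:limit}(a) still provides a norm-preserving limit $f\mapsto\sqrt{\mu_f}$ which realizes the limit metric. What remains open there is whether $\mu_\delta$ dominates all the $\mu_f$. Our argument for this rests on Lemma \ref{lem:extent}, which uses exponential decay in an essential way.

Theorem \ref{thm:gauss} does not use the dyadic structure, and the rate it gives is only logarithmic in the depth. The experiments in \cite{Ma} suggest that the sum in \eq{eq:goal3} decays like a power of $2^{-J}$. We have not proved this.

\begin{thebibliography}{WGB}

\bibitem[CE]{CE} H.~Cohn and N.~Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. \textbf{157} (2003), 689--714.

\bibitem[CL]{CL} W.~Czaja and W.~Li, \emph{Analysis of time-frequency scattering transforms}, Appl. Comput. Harmon. Anal. \textbf{47} (2019), 149--171.

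\bibitem[FGe]{FuGe} H.~F\"uhr and M.~Getter, \emph{Energy propagation in scattering convolution networks can be arbitrarily slow}, arXiv preprint, 2024.

\bibitem[FGh]{FuGh} H.~F\"uhr and M.~Ghandehari, \emph{Wavelet characterizations of the Sobolev wavefront set: bandlimited wavelets and compactly supported wavelets}, arXiv preprint, 2024.

\bibitem[Gr]{Gr} L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem[MK]{MK} H.~Maassen and B.~K\"ummerer, \emph{Purification of quantum trajectories}, in: Dynamics \& Stochastics, IMS Lecture Notes Monogr. Ser. \textbf{48} (2006), 252--261.

\bibitem[Ma]{Ma} S.~Mallat, \emph{Group invariant scattering}, Comm. Pure Appl. Math. \textbf{65} (2012), 1331--1398.

\bibitem[Nu]{Nu} D.~Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.

\bibitem[Wa]{Wa} I.~Waldspurger, \emph{Exponential decay of scattering coefficients}, in: Sampling Theory and Applications (SampTA), 2017, 143--146.

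\bibitem[WGB]{WGB} T.~Wiatowski, P.~Grohs and H.~B\"olcskei, \emph{Energy propagation in deep convolutional neural networks}, IEEE Trans. Inform. Theory \textbf{64} (2018), 4819--4842.

\bibitem[Wi]{Wi} D.~Williams, \emph{Probability with Martingales}, Cambridge University Press, 1991.

\end{thebibliography}

\end{document}
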